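# Polynomial rates for the error-in-variables problem with normal or unknown measurement error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonparametric regression with normal covariate error is known to have a logarithmic minimax rate. We show that this rate is exceptional when the response error is independent of the covariate and ordinary smooth of order $b$. Suppose that the design density is smooth and bounded away from zero on an interval. For a generic regression function with $s\ge5$ derivatives, we construct an estimator with rate $n^{-s/(2s+2b+1)}$ at all but finitely many points. Its uniform error is also polynomial, with an exponent that tends to $1/2$ as $s$ grows. Neither error distribution is known, no replicates or instruments are used, and the measurement error needs only mean zero and finitely many moments. Under normal measurement error the pointwise rate is minimax, even if both error laws are given. No polynomial rate is possible if the response error is normal or the regression function is locally constant.

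*AMS classification:* 62G05; 62G08; 62G20

## 1. Introduction

The theory of nonparametric regression with a mismeasured covariate rests on a dichotomy due to Fan and Truong (1993). The optimal rate is polynomial for ordinary smooth measurement error and logarithmic for super smooth error. With normal error and $s$ derivatives it is $(\log n)^{-s/2}$. Their estimator uses the deconvolution kernel of Stefanski and Carroll (1990). Delaigle, Fan and Carroll (2009) extended it to local polynomials, and Huang and Zhou (2017) obtained an alternative by deconvolving a naive fit. These estimators need the measurement error law, or replicates from which to estimate it, and their guaranteed rates are logarithmic when that law is normal.

A second line of work dispenses with such information by assuming that the covariate and the two errors are independent. Schennach and Hu (2013) proved that the regression function is then identified, apart from a parametric family of exceptions. Gassiat, Le Corff and Lehéricy (2022) proved identification for light-tailed signals under arbitrary noise. They obtained logarithmic rates for the signal density, as did Capitao-Miniconi, Gassiat and Lehéricy (2023) for its support. We know of no polynomial minimax rate for the regression function in this model.

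In this study we obtain such a rate, for a class of measurement errors that includes the normal. The rate has the ordinary smooth form found by Fan and Truong, but the order appearing in it belongs to the *response* error. The idea is to localize in the response. A level set of a generic regression function is finite, so finitely many moments determine it. Correcting finitely many moments for measurement error costs only a constant factor.

For a monotone function and a known response error law, this amounts to exchanging the two variables in the Fan–Truong estimator. The work lies in allowing several branches and in learning both error laws from the same data. We borrow the following ideas:

- recovering atoms from moments (Lindsay 1989; Wu and Yang 2020);
- unbiased correction of polynomials (Stefanski 1989);
- the cross-relation of blind channel identification (Xu, Liu, Tong and Kailath 1995);
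- identification through entire functions (Gassiat et al. 2022), of which Proposition 3.1 is a quantitative relative.

Section 2 presents the estimator and the conditions. Section 3 analyzes a pilot fit, and Section 4 derives the main result, Theorem 4.1. Lower bounds are given in Section 5, and Section 6 discusses what remains open. Detailed proofs are in Appendices A–E.

## 2. Existing and proposed estimators

We observe independent copies $(W_i,Y_i)$, $i=1,\dots,2n$, of
$$
W=X+U,\qquad Y=m(X)+\varepsilon, \tag{1}
$$
where $X$, $U$ and $\varepsilon$ are independent. The even sample size is a convenience for sample splitting. Let $f$ be the density of $X$ and $I$ its support. Let $g$ and $\phi$ be the density and characteristic function of $\varepsilon$. The unknown parameter $\theta$ consists of $m$, $f$ and both error laws. Write $\langle z\rangle=1+|z|$.

### 2.1 Deconvolution in the covariate

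The estimators of Delaigle et al. (2009) and Huang and Zhou (2017) divide a Fourier transform by the characteristic function of $U$. The former transforms the kernel, and the latter transforms the product of naive regression and density estimates. At bandwidth $h$ both use frequencies of order $1/h$. For normal $U$ this inflates the noise exponentially in $h^{-2}$, which forces $h$ to be logarithmic in $n$.

### 2.2 The proposed estimator

Let $\mathcal P_D$ be the polynomials of degree at most $D$, normed by the largest modulus of a coefficient. For $\omega\in\mathcal P_D$ define
$$
\mu_\omega(y)=\sum_{r\in I:\,m(r)=y}\frac{\omega(r)f(r)}{|m'(r)|},\qquad
\Phi_\omega(z)=E\{\omega(X)e^{zm(X)}\}=\int e^{zy}\mu_\omega(y)\,dy .
$$
Put $S\omega(x)=E\,\omega(x+U)$. If $\kappa_j$ are the cumulants of the centered variable $U$, then $S=\exp(\sum_{j=2}^D\kappa_j\partial^j/j!)$ on $\mathcal P_D$. Hence $S$ is invertible and
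$$
E\{(S^{-1}\omega)(W)e^{itY}\}=\phi(t)\Phi_\omega(it). \tag{2}
$$
Thus $\mu_\omega$ can be recovered by dividing by $\phi$ alone. Set
$$
h=n^{-1/(2s+2b+1)},\qquad T=1/h,\qquad \delta=n^{-1/2},
$$
so that $\delta T^{b+1/2}=h^s$.

**Step 1: the pilot fit.** Let $M_\theta(t)=(E_\theta W^je^{itY})_{j=0}^D$. Let $\hat M(t)$ and $\bar Y$ be the empirical versions of $M_\theta(t)$ and $E_\theta Y$ from the first $n$ observations. Define
$$
\Gamma(\theta)^2=|\bar Y-E_\theta Y|^2+\int\frac{|\hat M(t)-M_\theta(t)|^2}{\langle t\rangle^{3/2}}\,dt+h\int_{-T}^T|\hat M(t)-M_\theta(t)|^2dt .
$$
Choose $\tilde\theta$ in the class $\Theta$ of Section 2.3 with $\Gamma(\tilde\theta)\le\inf_\Theta\Gamma+\delta$. Since $\Gamma$ is a distance in a separable Hilbert space, the choice can be made measurably from a countable set. A tilde marks quantities computed under $\tilde\theta$.

**Step 2: a local correction.** Let $K$ be a kernel whose Fourier transform $\phi_K$ is smooth, real, even, supported in $[-1,1]$ and equal to one near zero. Put
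$$
\tilde K_h(v)=\frac1{2\pi}\int e^{-itv}\frac{\phi_K(ht)}{\tilde\phi(t)}\,dt .
$$
Let $\Xi$ consist of the endpoints of $I$ and the critical points of $m$ in $I$. For $x\in\tilde I\setminus\tilde\Xi$ define
$$
\Omega_x(w)=\prod_{\xi\in\tilde\Xi}(w-\xi)^9\prod_{r\in\tilde I\setminus\{x\}:\ \tilde m(r)=\tilde m(x)}(w-r)^2,\qquad \omega_x(w)=(w-x)\Omega_x(w),
$$
$$
C_n(x)=\frac{\tilde m'(x)|\tilde m'(x)|}{\tilde f(x)\Omega_x(x)}\cdot\frac1n\sum_{i=n+1}^{2n}(\tilde S^{-1}\omega_x)(W_i)\,\tilde K_h\{\tilde m(x)-Y_i\}.
$$
Set $C_n(x)=0$ at other points. The estimator is
$$
\hat m(x)=\tilde m(x)-[C_n(x)], \tag{3}
$$
where $[\cdot]$ denotes projection onto $[-h^{s-1},h^{s-1}]$. The squared factors in $\Omega_x$ remove the other branches of the curve. The ninth powers suppress the singularities of $\mu_\omega$, which would otherwise magnify the error in $\tilde\phi$.

### 2.3 Preamble for asymptotic analyses

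Fix an integer $s\ge5$ and numbers $b\ge1$, $L>1$ and $L'>0$. The $C^s$ norm is the largest supremum norm of the derivatives of orders $0,\dots,s$. The class $\Theta$ is defined by three conditions.

**Condition X.** The support $I$ is an interval in $[-L,L]$, $f\ge1/L$ on $I$, and $\|f\|_{C^{s-1}(I)}\le L$.

**Condition M.** $\|m\|_{C^s(\mathbb R)}\le L$, and

1. $|m'|+|m''|\ge1/L$ on $I$, and $|m'|\ge1/L$ at the endpoints of $I$;
2. for some $x^*\in I$, $m(x^*)-m(x)\ge(x-x^*)^2/L$ for all $x\in I$;
3. $\max_I|m''|\ge1/L$.

**Condition E.** $E\varepsilon=0$, $E\varepsilon^2\le L$, $g\le L$, and $|\phi(t)|\ge\langle t\rangle^{-b}/L$ for all $t$. Also $EU=0$ and $EU^{2D}\le L'$.

Condition M holds for some $L$ whenever $m$ is not affine, has a unique maximizer, has only nondegenerate critical points, and has nonzero slope at the endpoints. Such functions form an open dense subset of $C^s(I)$.

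Condition E allows Laplace response errors, centered gamma errors of shape at least one, and centered normal errors with any positive proportion of Laplace contamination. The measurement error may be normal, skewed or discrete, and its characteristic function may vanish.

**Definition.** A level $y\in m(I)$ is *$\eta$-regular* if its distance from $m(\Xi)$ is at least $\eta$. Let $I_\eta$ be the set of $x\in I$ for which $m(x)$ is $\eta$-regular.

We write $\lesssim$ for inequality up to a constant that does not depend on $n$ or on the parameters in $\Theta$. Put $H(z)=\max_{x\in I}\{m(x)\operatorname{Re}z\}$ and
$$
A(z)=\big(E\,W^je^{zm(X)}\big)_{j=0}^D,\qquad\text{so that } M_\theta(t)=\phi(t)A(it).
$$
The following facts are proved in Appendix A.

**Lemma 2.1.** *There are $J$, $D_0$ and $c_*>0$, depending only on $L$, with the following properties.*

*(a) The points of $\Xi$ are at least $c_*$ apart. On $I$, $|m'(x)|\gtrsim\min\{1,d(x)\}$, where $d(x)$ is the distance to the critical points in $I$. An interval of length $2c_*$ contains at most two solutions in $I$ of $m(x)=y$. The set $\Xi$ and each level set in $I$ have at most $J$ points.*

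*(b) For all $z\in\mathbb C$, $|A(z)|+|A'(z)|\lesssim\langle z\rangle^{-1/2}e^{H(z)}$.*

*(c) If $\omega\in\mathcal P_D$ vanishes to order $9$ on $\Xi$, then $\int\langle t\rangle^8|\Phi_\omega(it)|^2dt\lesssim\|\omega\|^2$.*

*(d) If $D\ge D_0$, then $|A(z)|\gtrsim\langle z\rangle^{-1}e^{H(z)}$ for all $z\in\mathbb C$.*

From now on
$$
D=\max\{D_0,(6s+10)J\},\qquad k=\lceil b\rceil+5,\qquad R=\delta^{-1/(b+4)} .
$$
Note that $T/R\to0$. Every point of $I$, apart from at most $J^2$ of them, lies in $I_\eta$ for some $\eta>0$.

## 3. Asymptotic error of the pilot fit

At the true parameter $E\Gamma(\theta)^2\lesssim\delta^2$. The event $\{\Gamma(\theta)\le C_0\delta\}$ therefore has probability at least $1-O(C_0^{-2})$, uniformly over $\Theta$. On this event $e=M_\theta-M_{\tilde\theta}$ satisfies
$$
|E_\theta Y-E_{\tilde\theta}Y|\lesssim\delta,\qquad\int\frac{|e(t)|^2}{\langle t\rangle^{3/2}}\,dt\lesssim\delta^2,\qquad\int_{-T}^T|e(t)|^2dt\lesssim\delta^2T. \tag{4}
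$$
This section is deterministic. It concerns any $\theta,\tilde\theta\in\Theta$ that satisfy (4), for large $n$. Constants may depend on $C_0$ and on a fixed $\eta$.

### 3.1 The error distributions

If $e=0$, then $\tilde A$ is a scalar multiple of $A$. By Lemma 2.1(d) the multiplier is an entire function without zeros, and its growth forces it to be an exponential. To make this argument stable, define
$$
\lambda(z)=\frac{\sum_j\tilde A_j(z)\overline{A_j(z)}}{|A(z)|^2},\qquad u_j=\frac{\kappa_j-\tilde\kappa_j}{j!},\qquad V=S\tilde S^{-1}=\exp\Big(\sum_{j=2}^Du_j\partial^j\Big).
$$

**Proposition 3.1.** *There is a real polynomial $P(z)=1+\sum_{j=2}^{k-1}c_jz^j$, with $|c_j|\lesssim R^{-j}$, such that*
$$
|\lambda(z)-P(z)|\lesssim\delta\langle z\rangle^{b+4}\qquad(|z|\le R/2).
$$
*Moreover $|u_j|\lesssim R^{-1/2}$ for $2\le j\le D$, and $|u_j|\lesssim h^s$ for $j>6s$.*

The proof is in Appendix B. Put $c_j=0$ for $j\ge k$, and let $\nu$ be the largest of all the $|c_j|$ and $|u_j|$. Then $\nu\lesssim R^{-1/2}$.

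Let $\rho=\phi/\tilde\phi$. On the imaginary axis $\rho A=\tilde A+e/\tilde\phi$, while $\lambda A$ is the orthogonal projection of $\tilde A$ onto the complex line through $A$. Consequently
$$
|\rho(t)-\lambda(it)|\lesssim\langle t\rangle^{b+1}|e(t)|,\qquad
|\tilde\Phi_\omega(it)-\lambda(it)\Phi_{V\omega}(it)|\lesssim\|\omega\|\langle t\rangle^b|e(t)| . \tag{5}
$$
Define the negative Sobolev distances
$$
Z_j^2=\sum_{l=0}^{2J}\int\langle t\rangle^{-2j}|\tilde\Phi_{x^l}(it)-\Phi_{x^l}(it)|^2dt .
$$
For $|t|\le R/2$, Proposition 3.1 and (5) bound each difference by a multiple of $(\nu+\delta)\langle t\rangle^{k-1}+\langle t\rangle^b|e(t)|$. For larger $|t|$ the same bound holds because the difference is bounded. Hence
$$
Z_k\lesssim\nu+\delta,\qquad Z_1\lesssim(\nu+\delta)^{1/(2k+1)}. \tag{6}
$$
The second inequality follows from $Z_1^2\lesssim\tau^{2k}Z_k^2+\tau^{-1}$, valid for all $\tau\ge1$.

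### 3.2 The whole curve

**Lemma 3.2.** *Let $I_0\subset I$ be an interval of length $\ell\le1$, and let $d\le1$. Suppose that $|x-r|\ge d$ whenever $x\in I_0$, $r\in\tilde I$ and $\tilde m(r)=m(x)$. Then $d\,\ell^{2j+4}\lesssim Z_j$ for $1\le j\le s$.*

The proof is in Appendix C. Let $d_H$ be the Hausdorff distance between the graph of $m$ over $I$ and that of $\tilde m$ over $\tilde I$. By symmetry we may suppose that it is attained at a point of the first graph. The distance to the second graph then exceeds $d_H/2$ over an interval of length of order $d_H$. Lemma 3.2 gives
$$
d_H^{\,2j+5}\lesssim Z_j\qquad(1\le j\le s). \tag{7}
$$
Take $j=1$ and use (6). Since $\tilde m$ is Lipschitz,
$$
\sup_I|\tilde m-m|\lesssim d_H\lesssim n^{-\gamma},\qquad\gamma=\frac1{28(b+4)(2k+1)} . \tag{8}
$$
In particular the endpoints of $I$ and $\tilde I$ differ by $o(1)$. By interpolation, $\tilde m'-m'=o(1)$ on $I\cup\tilde I$. Lemma 2.1(a) then shows that $\Xi$ and $\tilde\Xi$ are within $o(1)$ of each other, and so are $m(\Xi)$ and $\tilde m(\tilde\Xi)$.

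### 3.3 Regular levels

Near an $\eta$-regular level $y$, the solutions of $m(r)=y$ form $C^s$ branches $r_i(y)$. They are bounded away from each other and from $\Xi$. Their weights $q_i=f(r_i)|r_i'|$ are bounded in $C^{s-1}$ and bounded away from zero, and $\mu_\omega=\sum_iq_i\,\omega(r_i)$.

By Section 3.2 the same holds for $\tilde m$. The two sets of branches can be paired so that $\Delta(y)=\max_i|\tilde r_i(y)-r_i(y)|=o(1)$ uniformly.

Call $\omega\in\mathcal P_D$ *admissible* if $\|\omega\|\lesssim1$ and $\omega$ vanishes to order $9$ on $\tilde\Xi$. Define
$$
N_\omega(y)=\frac1{2\pi}\int e^{-ity}\phi_K(ht)\rho(t)\Phi_{V\omega}(it)\,dt,\qquad
\beta(y)=\Big|\int e^{-ity}\phi_K(ht)\frac{e(t)}{\tilde\phi(t)}\,dt\Big| .
$$
By (4), Plancherel's identity and the Cauchy–Schwarz inequality,
$$
\|\beta\|_2\lesssim h^s,\qquad\|\beta\|_\infty\lesssim h^{s-1/2}. \tag{9}
$$

**Lemma 3.3.** *For admissible $\omega$ and $\eta$-regular $y$,*
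$$
\begin{aligned}
N_\omega(y)={}&\mu_\omega(y)+\sum_{j=2}^{s-1}(-1)^jc_j\mu_\omega^{(j)}(y)+\sum_{j=2}^{6s}u_j\mu_{\omega^{(j)}}(y)\\
&+O\Big\{h^s+\nu^2+h^{s-1}\sum_i|\omega(r_i(y))|\Big\},
\end{aligned} \tag{10}
$$
$$
N_\omega(y)=\tilde\mu_\omega(y)+O\Big\{h^s+\beta(y)+h^{s-1}\sum_i|\omega(\tilde r_i(y))|\Big\}. \tag{11}
$$

The proof is in Appendix D. Equating the two expansions gives a triangular system for the $c_j$ and $u_j$.

**Proposition 3.4.** *We have $\nu\lesssim h^s$. At $\eta$-regular levels, $\Delta\lesssim h^{s-1/2}$ and $|\tilde q_i-q_i|\lesssim h^{s-1}$.*

*Proof.* Fix $y$ and label any one branch as $r_1$. With the points $r_i=r_i(y)$ held fixed, let
$$
\omega_j(x)=(x-r_1)^j\,\Omega(x),\qquad\Omega(x)=\prod_{i\ne1}(x-r_i)^{6s+1}\prod_{\xi\in\tilde\Xi}(x-\xi)^9,\qquad0\le j\le6s .
$$
These polynomials are admissible, and $|\Omega(r_1)|\gtrsim1$.

For $j=1$ we have $\mu_{\omega_1}(y)=0$ and $\tilde\mu_{\omega_1}(y)=\tilde q_1\Omega(\tilde r_1)(\tilde r_1-r_1)+O(\Delta^2)$. Lemma 3.3 gives $|\tilde r_1-r_1|\lesssim\nu+h^s+\beta(y)+o(\Delta)$. The labelling was arbitrary, so the first inequality below holds. The choice $j=0$ then gives the second:
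$$
\Delta(y)\lesssim\nu+h^s+\beta(y),\qquad|\tilde q_i-q_i|\lesssim\nu+h^{s-1}+\beta(y). \tag{12}
$$

Now let $2\le j\le6s$. Then $\tilde\mu_{\omega_j}(y)=O(\Delta^2)$ and $\mu_{\omega_j}(y)=0$. In the two sums of (10), all terms of index below $j$ vanish. The terms of index $j$ add up to
$$
j!\,q_1\Omega(r_1)\{u_j+(-r_1'(y))^jc_j\}.
$$
For $j\ge s$ the term in $c_j$ is absent from (10), but it may be included because $c_j=O(h^s)$. Using (12) to bound $\Delta^2$, we obtain
$$
|u_j+(-r_1'(y))^jc_j|\lesssim\sum_{i>j}(|c_i|+|u_i|)+h^s+\nu^2+\beta(y). \tag{13}
$$

By Condition M(3), $I$ contains an interval of length $\gtrsim1$ on which both $|m'|$ and $|m''|$ are $\gtrsim1$. The images of its two outer thirds have length $\gtrsim1$. For some fixed $\eta_0>0$, at least half of each image consists of $\eta_0$-regular levels. By (9), each image therefore contains such a level with $\beta(y)\lesssim h^s$.

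At these two levels, let $r_1$ be the branch lying in the chosen interval. The two values of $|r_1'|^j$ differ by an amount $\gtrsim1$. Solving the two inequalities (13) gives
$$
|u_j|+|c_j|\lesssim\sum_{i>j}(|c_i|+|u_i|)+h^s+\nu^2 .
$$
Proposition 3.1 bounds all coefficients of index above $6s$ by $O(h^s)$. Downward induction now yields $\nu\lesssim h^s+\nu^2$. Since $\nu=o(1)$, we have $\nu\lesssim h^s$. The other claims follow from (9) and (12). $\square$

This also sharpens (8). Suppose $s>2k+4$, and put $\Delta_*=\sup_{I\cap\tilde I}|\tilde m-m|$. The Landau–Kolmogorov inequality bounds the $j$th derivative of $\tilde m-m$ on $I\cap\tilde I$ by $O(\Delta_*^{1-j/s})$. Hence $|\tilde m-m|\ge\Delta_*/2$ on an interval of length of order $\Delta_*^{1/s}$.

Lemma 3.2 applies there with $d$ of order $\Delta_*$. With (6) it gives $\Delta_*^{1+(2k+4)/s}\lesssim Z_k\lesssim h^s$, so $\Delta_*\lesssim h^{s-2k-4}$.

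Next, (7) with $j=k$ gives $d_H\lesssim h$. Taylor expansion from an endpoint of $I\cap\tilde I$ bounds $|\tilde m-m|$ on $I\setminus\tilde I$ by a multiple of $\sum_{j=0}^s\Delta_*^{1-j/s}h^j\lesssim\Delta_*+h^s$. Thus
$$
\sup_I|\tilde m-m|\lesssim h^{s-2k-4}. \tag{14}
$$

## 4. Asymptotic bias and variance

### 4.1 Derivations

We condition on the first half of the sample and assume (4). Let $x\in I_\eta$ and $y=\tilde m(x)$. By (8), $y$ is $\eta/2$-regular for large $n$, and we may label the branches so that $x=\tilde r_1(y)$.

Proposition 3.4 gives $|\tilde m-m|\lesssim h^{s-1/2}$ on a neighborhood of $x$ of fixed size. Interpolation with the bounded second derivative then gives $|\tilde m'(x)-m'(x)|\lesssim h^2$.

By (2), the average in $C_n(x)$ has conditional mean $N_{\omega_x}(y)$. The polynomial $\omega_x$ is admissible. It vanishes at $x$ and has double zeros at the other $\tilde r_i(y)$. Therefore (10) and Proposition 3.4 give
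$$
N_{\omega_x}(y)=q_1\Omega_x(r_1)(r_1-x)+O(h^s)=\tilde q_1\Omega_x(x)(r_1-x)+O(h^s).
$$
Here $\tilde q_1=\tilde f(x)/|\tilde m'(x)|$ and $|\Omega_x(x)|\gtrsim1$. Hence
$$
EC_n(x)=\tilde m'(x)(r_1-x)+O(h^s)=m'(x)(r_1-x)+O(h^s).
$$
Since $m(r_1)=y=\tilde m(x)$, Taylor's formula shows that the last expression equals $\tilde m(x)-m(x)+O(h^s)$. The conditional bias of $\tilde m(x)-C_n(x)$ is thus $O(h^s)$.

Given $(X,\varepsilon)$, the second moment of $(\tilde S^{-1}\omega_x)(W)$ is bounded. The density of $Y$ is at most $L$. It follows that
$$
\operatorname{Var}C_n(x)\lesssim n^{-1}\int\tilde K_h^2\lesssim n^{-1}T^{2b+1}=h^{2s}.
$$
For large $n$ the target $\tilde m(x)-m(x)$ lies in $[-h^{s-1},h^{s-1}]$, so the projection in (3) cannot increase the error. The conditional mean squared error of $\hat m(x)$ is therefore $O(h^{2s})$, uniformly on $I_\eta$.

At every point, $|\hat m-\tilde m|\le h^{s-1}$, so (8) and (14) carry over to $\hat m$. Markov's inequality, with $C_0$ taken arbitrarily large, now gives the main result.

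**Theorem 4.1.** *Assume model (1) and Conditions X, M and E. The following hold uniformly over $\theta\in\Theta$.*

*(a) For every $\eta>0$,*
$$
\lim_{C\to\infty}\limsup_{n\to\infty}\ \sup_{\theta\in\Theta}\ \sup_{x\in I_\eta}\operatorname{pr}_\theta\big\{|\hat m(x)-m(x)|>Cn^{-s/(2s+2b+1)}\big\}=0,
$$
*and $\int_{I_\eta}(\hat m-m)^2=O_P(n^{-2s/(2s+2b+1)})$.*

*(b) On the whole support, including its endpoints and the turning points of $m$,*
$$
\sup_I|\hat m-m|=O_P\Big(\min\big\{n^{-\gamma},\ n^{-(s-2\lceil b\rceil-14)/(2s+2b+1)}\big\}\Big),
$$
*where $\gamma>0$, given in (8), depends only on $b$.*

*(c) The cumulants of the measurement error satisfy $\tilde\kappa_j-\kappa_j=O_P(n^{-s/(2s+2b+1)})$ for $2\le j\le D$.*

### 4.2 Comparison with deconvolution in the covariate

Take normal measurement error, Laplace response error and $s=5$. The classical rate is $(\log n)^{-5/2}$, with the measurement error variance known. Theorem 4.1(a) gives $n^{-1/3}$, with both error laws unknown. If $m$ and $f$ are infinitely differentiable, part (b) gives uniform error $O_P(n^{-1/2+\epsilon})$ for any $\epsilon>0$, on choosing $s$ large.

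This does not contradict the lower bound of Fan and Truong (1993). Their class imposes neither Condition M nor an independent, ordinary smooth response error. The next section shows that restrictions of both kinds are needed.

## 5. Lower bounds

In this section $U\sim N(0,\sigma^2)$ with $\sigma>0$, and estimators may use both error laws. The first result requires a response error that is no rougher than order $b$.

**Condition G.** For some $a>0$, we have $Ee^{a|\varepsilon|}<\infty$, $g(y)\gtrsim e^{-2a|y|}$, and $|Ee^{(\pm a+it)\varepsilon}|\lesssim\langle t\rangle^{-b}$.

For $b>1$, Conditions E and G hold with $a=3/4$ and large $L$ when $\phi(t)=(1+t^2)^{-b/2}$. The case $b=2$ is the Laplace law. For $b=1$ one may take a centered, unequally weighted mixture of a standard exponential law and its reflection.

**Theorem 5.1.** *Let $\theta_0\in\Theta$ satisfy Condition G, and Conditions X and M with $L/2$ in place of $L$. Suppose that $m_0$ and $f_0$ are infinitely differentiable and that $x_0\in I_\eta(\theta_0)$. Then, for some $c>0$,*
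$$
\liminf_{n\to\infty}\ \inf_{\check m}\ \sup_\theta\operatorname{pr}_\theta\big\{|\check m(x_0)-m(x_0)|\ge c\,n^{-s/(2s+2b+1)}\big\}\ge\tfrac14 .
$$
*The supremum is over those $\theta\in\Theta$ that have the error laws of $\theta_0$ and satisfy $x_0\in I_\eta(\theta)$.*

The pointwise rate in Theorem 4.1(a) is therefore minimax, with no logarithmic gap. Knowing the two error laws would not improve it.

**Theorem 5.2.** *Let $m_0$ and $f_0$ be infinitely differentiable, with $f_0$ positive on its compact support $I$, and let $x_0$ be interior to $I$. Suppose that either*

*(i) $\varepsilon$ is nondegenerate normal and $m_0'(x_0)\ne0$, or*

*(ii) $\varepsilon$ has any density and $m_0$ is constant near $x_0$.*

*Then, for every $\gamma'>0$ and every $C^s\times C^{s-1}$ neighborhood $\mathcal V$ of $(m_0,f_0)$,*
$$
\liminf_{n\to\infty}\ \inf_{\check m}\ \sup_{(m,f)\in\mathcal V}\operatorname{pr}\{|\check m(x_0)-m(x_0)|\ge n^{-\gamma'}\}\ge\tfrac14 .
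$$

Both theorems are proved in Appendix E.

Jiang, Ma and Carroll (2018) state error-free rates for a spline estimator with a compactly supported covariate and known error densities. They assume that the derivative of their estimating function has singular values bounded away from zero. Theorems 5.1 and 5.2 show that, under normal measurement error and the response errors considered here, no estimator attains those rates uniformly over smoothness balls.

## 6. Discussion

Under normal measurement error, whether a generic curve can be estimated at a polynomial rate depends on the response error. The answer is yes for ordinary smooth response errors, and no for normal ones. In the first case, the pointwise rate is not affected by ignorance of either error law.

Condition M(2) cannot simply be removed when the law of $U$ is unknown. Let $m(x)=\cos2\pi x$, and let $X$ be uniform on $[1/8,17/8]$. Write $X=X_0+B$, with $X_0$ uniform on $[1/8,9/8]$ and $B$ an independent fair Bernoulli variable. The covariate $X_0+1/2$, the measurement error $U+B-1/2$ and the regression function $-m$ produce the same observations.

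Several questions remain. We have not determined the optimal rate at the finitely many exceptional points, and the exponents in Theorem 4.1(b) and (c) are not claimed to be sharp. The proof uses a scalar covariate, $s\ge5$, and a design density bounded away from zero. The pilot requires the constants defining $\Theta$ and a nonconvex minimization. We give no efficient algorithm or numerical study, so an adaptive and practical version is still needed.

## Appendix A: Proof of Lemma 2.1

**(a)** At a critical point $|m''|\ge1/L$, so $m''$ keeps its sign within distance $1/(2L^2)$. Critical points are at least $1/L^2$ from the endpoints, and $I$ has length at least $1/L$. Thus the points of $\Xi$ are separated.

If $|m'(x)|$ is below a sufficiently small constant, then $|m''|\ge1/(4L)$ on a fixed neighborhood of $x$. So $m'$ has a zero within $4L|m'(x)|$ of $x$. Between $x$ and that zero $|m'|<1/L$, so no endpoint intervenes and the zero lies in $I$. This proves the lower bound on $|m'|$.

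Three nearby solutions of $m(x)=y$ would give nearby zeros of $m'$ and $m''$ by Rolle's theorem, contradicting M(1). The counting bounds follow.

**(b)** Put $\mathcal Lu=(u/m')'$. On an interval without critical points,
$$
\int ue^{zm}=z^{-1}\big[ue^{zm}/m'\big]-z^{-1}\int(\mathcal Lu)e^{zm}. \tag{A.1}
$$
Take $u=\omega f$ or $u=\omega fm$, with $\|\omega\|\lesssim1$. The $\tau$-neighborhoods of the critical points contribute $O(\tau e^H)$. By (a) and (A.1), the rest contributes $O\{e^H/(\tau|z|)\}$. Choose $\tau=|z|^{-1/2}$ for $|z|\ge1$; for $|z|<1$ the claim is trivial. The coordinates of $A$ are the $\Phi_{Sx^j}$, so (b) follows.

**(c)** Let $u=\omega f$. The $j$th derivative of the contribution of one monotone piece to $\mu_\omega$ is $\pm(\mathcal L^ju/m')\circ r$, where $r$ is the inverse of $m$ on that piece.

For $j\le4$, $\mathcal L^ju$ is a sum of terms $u^{(i)}(m')^{-l}$ with bounded coefficients and $i+l\le2j$. At distance $d$ from $\Xi$, the derivative is therefore $O(\|\omega\|d^{8-2j})$. Each contribution thus extends by zero to a compactly supported function with bounded weak fourth derivative. Plancherel's identity gives (c).

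**(d)** Since $S^{-1}$ is bounded on $\mathcal P_D$, we have $|A(z)|\gtrsim|\Phi_\omega(z)|/\|\omega\|$ for every nonzero $\omega\in\mathcal P_D$. It suffices to find a suitable $\omega$ for each $z$.

Suppose $\operatorname{Re}z\ge0$. The other case follows on replacing $m$ by $-m$, since M(2) is not used here. Let $x^*$ maximize $m$ on $I$, and take $\omega=\prod_{\xi\in\Xi\setminus\{x^*\}}(x-\xi)^9$. Then $|\omega(x^*)|\gtrsim1$.

If $x^*$ is an endpoint, two applications of (A.1) give
$$
\Phi_\omega(z)=\pm\frac{\omega(x^*)f(x^*)}{z\,m'(x^*)}\,e^{zm(x^*)}+O(|z|^{-2}e^{H(z)}).
$$

If $x^*$ is interior, substitute $m(x)=m(x^*)-v^2$ on a fixed neighborhood of it. That neighborhood contributes $e^{zm(x^*)}\int_{-c}^ca(v)e^{-zv^2}dv$, where $a$ is bounded in $C^2$ and $|a(0)|\gtrsim1$. Write $a(v)=a(0)+va_1(v)$ and integrate the second term by parts. The integral equals $a(0)(\pi/z)^{1/2}+O(1/|z|)$. By (A.1), the rest of $I$ contributes $O(e^H/|z|)$.

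This proves (d) for $|z|\ge R_0$, where $R_0$ depends only on $L$.

For $|z|\le R_0$, Jackson's theorem gives a complex polynomial $\omega$ with $|\omega e^{zm}-1|\le1/2$ on $[-L,L]$. Its degree and coefficients are bounded in terms of $L$. Then $|\Phi_\omega(z)|\ge1/2$, which completes the proof. $\square$

## Appendix B: Proof of Proposition 3.1

**Step 1: the cross-relation.** Let $G=A\wedge\tilde A$ be the vector of minors $A_j\tilde A_l-A_l\tilde A_j$, $j<l$. On the imaginary axis $\phi\,G=e\wedge\tilde A$. By Lemma 2.1(b),
$$
|G(it)|\lesssim\langle t\rangle^{b-1/2}|e(t)|.
$$
Each minor is the Laplace transform of a finite signed measure supported in $m(I)+\tilde m(\tilde I)\subset[-2L,2L]$. Thus $t\mapsto G(it)$ is reproduced by convolution with a fixed Schwartz function. The Cauchy–Schwarz inequality and (4) give $|G(it)|\lesssim\delta\langle t\rangle^{b+1/4}$.

The function $G(z)e^{-z(\max m+\max\tilde m)}(1+z)^{-b-1/4}$, with maxima over the respective supports, is bounded and holomorphic in the right half-plane. By the Phragmén–Lindelöf principle it is bounded there by its supremum on the imaginary axis. Arguing likewise on the left, we obtain for all $z$
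$$
|G(z)|\lesssim\delta\langle z\rangle^{b+1/4}e^{H(z)+\tilde H(z)},\qquad
\vartheta(z):=\frac{|G(z)|}{|A(z)||\tilde A(z)|}\lesssim\delta\langle z\rangle^{b+9/4}. \tag{B.1}
$$

**Step 2: $\log\lambda$ is nearly holomorphic.** Choose a noninteger $B\in[b+15/4,\,b+4)$, and put $R_*=\delta^{-1/B}$. Then $R/R_*$ is a negative power of $n$, and $\vartheta=o(1)$ on $|z|\le R_*$.

Lagrange's identity gives
$$
|\tilde A-\lambda A|=\vartheta|\tilde A|,\qquad|\lambda|=(1-\vartheta^2)^{1/2}|\tilde A|/|A|.
$$
So $\lambda$ has a smooth logarithm $\Lambda$ on this disc. Direct differentiation gives
$$
\bar\partial\lambda=|A|^{-2}\sum_j(\tilde A_j-\lambda A_j)\overline{A_j'} .
$$
By Lemma 2.1(b) and (d), on the disc,
$$
|\bar\partial\Lambda|\lesssim\vartheta\,\frac{|A'|}{|A|}\lesssim\delta\langle z\rangle^{B-1},\qquad\operatorname{Re}\Lambda=\tilde H-H+O(\log n). \tag{B.2}
$$
On a fixed small disc about zero, $A_0$ and $\tilde A_0$ are close to one and $\tilde A_0-\lambda A_0=O(\delta)$. We may therefore choose the branch so that, on this small disc,
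$$
\Lambda=\log\tilde A_0-\log A_0+O(\delta). \tag{B.3}
$$

**Step 3: removing the nonholomorphic part.** Let $p=\lceil B\rceil$. With $d\mathsf a$ denoting area measure, define
$$
v(z)=\frac1\pi\int_{|\zeta|<1}\frac{\bar\partial\Lambda(\zeta)}{z-\zeta}\,d\mathsf a+\frac1\pi\int_{1\le|\zeta|<R_*}\Big(\frac z\zeta\Big)^p\frac{\bar\partial\Lambda(\zeta)}{z-\zeta}\,d\mathsf a .
$$
The second kernel differs from the Cauchy kernel by a polynomial in $z$. Hence $\bar\partial v=\bar\partial\Lambda$, and $F=\Lambda-v$ is holomorphic on $|z|<R_*$.

We claim that $|v(z)|\lesssim\delta\langle z\rangle^B$. The first integral is $O(\delta)$, and so is the second when $|z|\le2$. For $|z|>2$, split the second integral at $|\zeta|=|z|/2$ and $|\zeta|=2|z|$. By (B.2), the three parts are bounded by multiples of
$$
\delta|z|^{p-1}\int_1^{|z|}r^{B-p}\,dr,\qquad\delta|z|^B,\qquad\delta|z|^p\int_{|z|}^\infty r^{B-p-1}\,dr .
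$$
Each is $O(\delta|z|^B)$, because $p-1<B<p$. In particular $v=O(1)$ on the disc.

**Step 4: a Liouville argument.** There are real $a_1,a_2$ with $\tilde H(z)-H(z)=a_1\operatorname{Re}z+a_2|\operatorname{Re}z|$. Write $F=\sum_jF_jz^j$. By (B.3), Cauchy's estimate and the first part of (4),
$$
F_0=O(\delta),\qquad F_1=E_{\tilde\theta}Y-E_\theta Y+O(\delta)=O(\delta).
$$
Averaging $\operatorname{Re}F$ over the circle $|z|=R_*/2$ and using (B.2) gives $|a_2|R_*\lesssim\log n$. Therefore $|\operatorname{Re}\{F(z)-a_1z\}|\lesssim\log n$ throughout the disc. Carathéodory's coefficient inequality yields $|F_j|\lesssim R_*^{-j}\log n$, uniformly in $j\ge2$.

It follows that $F$ is bounded on $|z|\le R$. The Taylor coefficients $c_j$ of $e^F$ then satisfy $|c_j|\lesssim R^{-j}$, $c_0=1+O(\delta)$ and $c_1=O(\delta)$. They are real, because the construction commutes with complex conjugation.

Take $P=1+\sum_{j=2}^{k-1}c_jz^j$. For $|z|\le R/2$,
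$$
|\lambda-P|\le|e^{F+v}-e^F|+|e^F-P|\lesssim\delta\langle z\rangle^B+(|z|/R)^k\lesssim\delta\langle z\rangle^{b+4}.
$$

**Step 5: the cumulants of $U$.** For real $\tau\ge1$, let $X_\tau$ have density proportional to $fe^{\tau m}$ and be independent of $U$. Then $A(\tau)/A_0(\tau)$ is the moment vector of $X_\tau+U$.

Since $m$ is Lipschitz and $f\ge1/L$, we have $A_0(\tau)\gtrsim\tau^{-1}e^{H(\tau)}$. Condition M(2) then gives $E|X_\tau-x^*|^j\lesssim\tau^{(1-j)/2}$. By Hölder's inequality, the $j$th cumulant of $X_\tau$ obeys the same bound for $j\ge2$. The same is true under $\tilde\theta$.

By (B.1), the two moment vectors differ by $O(\delta\tau^{b+9/4})$. They are bounded, so their cumulants differ by the same order. Hence
$$
|u_j|\lesssim\tau^{(1-j)/2}+\delta\tau^{b+9/4}.
$$
The choice $\tau=R$ gives $|u_j|\lesssim R^{-1/2}$. For $j>6s$, the choice $\tau=T^{1/3}$ gives $|u_j|\lesssim h^s+\delta T^{b+1/2}=2h^s$. $\square$

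## Appendix C: Proof of Lemma 3.2

By Lemma 2.1(a), $I_0$ contains an interval of length $\gtrsim\ell$ on which $|m'|\gtrsim\ell$. Its image has length $\gtrsim\ell^2$. The image therefore contains an interval $\mathcal Y$ of length of order $\ell^2$, at distance $\gtrsim\ell^2$ from $m(\Xi)\cup\tilde m(\tilde\Xi)$.

Let $r_i$ and $\tilde r_i$ be the inverse branches of $m$ and $\tilde m$ over $\mathcal Y$, with $r_1$ lying in $I_0$. Their numbers need not agree. Second derivatives are bounded, so each branch is at distance $\gtrsim\ell$ from the critical points of its own function. This has two consequences:

- distinct branches of the same function are $\gtrsim\ell$ apart, since a critical point lies between them;
- the derivative of order $l\le s$ of each branch is $O(\ell^{-2l})$.

Let $\chi\ge0$ be a fixed smooth bump rescaled to $\mathcal Y$, and set
$$
\Psi(x,y)=\chi(y)\prod_i\{x-\tilde r_i(y)\}\prod_{i\ne1}\{x-r_i(y)\}=\sum_{l\le2J}\chi_l(y)x^l .
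$$
Each $\chi_l$ has Sobolev $H^j$ norm $O(\ell^{-2j})$. The function $\Psi$ vanishes on the graph of $\tilde m$ over $\tilde I$, and on every branch of $m$ except $r_1$. By Plancherel's identity,
$$
\Big|\int\chi\,q_1\prod_i(r_1-\tilde r_i)\prod_{i\ne1}(r_1-r_i)\,dy\Big|=\Big|\sum_l\int\chi_l\,(\mu_{x^l}-\tilde\mu_{x^l})\,dy\Big|\lesssim\ell^{-2j}Z_j .
$$
In the first product, at most two factors have modulus below $c_*$. The smallest is at least $d$, and the next is $\gtrsim\ell$. In the second product at most one factor has modulus below $c_*$, and it is $\gtrsim\ell$.

The integrand has constant sign, $q_1\gtrsim1$, and $\int\chi\gtrsim\ell^2$. The left side is therefore $\gtrsim d\ell^4$. $\square$

## Appendix D: Proof of Lemma 3.3

**Step 1: a Taylor expansion.** For $\|\omega\|\lesssim1$ and $|v|\le\eta/4$,
$$
\mu_\omega(y-v)=\sum_{j<s}\frac{(-v)^j}{j!}\mu_\omega^{(j)}(y)+O\Big\{|v|^s+|v|^{s-1}\sum_i|\omega(r_i(y))|\Big\}. \tag{D.1}
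$$
To see this, write $\omega\circ r_i=\omega(r_i(y))+a_i$, where $a_i$ is bounded in $C^s$ and $a_i(y)=0$. The constant part gives the second error term. The derivative of order $s-1$ of $q_ia_i$ changes by $O(|v|)$ between $y$ and $y-v$. Indeed, the only term in Leibniz's formula that need not be Lipschitz is $q_i^{(s-1)}a_i$, and it is $O(|v|)$. This gives the first error term.

Let $K_h=h^{-1}K(\cdot/h)$ and $K_h^P=P(-\partial)K_h$. Since $|c_j|\lesssim h^j$, the functions $hK_h^P(h\,\cdot)$ are bounded in the Schwartz space. Convolution with $K_h^P$ acts on polynomials as $P(-\partial)$. Also $\|\mu_\omega\|_1\lesssim1$, so the region $|v|>\eta/4$ contributes $O(h^s)$ to the convolution. Thus (D.1) gives
$$
K_h^P*\mu_\omega(y)=\mu_\omega(y)+\sum_{j=2}^{s-1}(-1)^jc_j\mu_\omega^{(j)}(y)+O\Big\{h^s+h^{s-1}\sum_i|\omega(r_i(y))|\Big\}. \tag{D.2}
$$

**Step 2: proof of (11).** The identity $\rho A=\tilde A+e/\tilde\phi$ gives $N_\omega(y)=K_h*\tilde\mu_\omega(y)+O\{\beta(y)\}$. Apply (D.2) under $\tilde\theta$, with $P=1$.

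**Step 3: proof of (10).** Proposition 3.1, (4) and (5) give
$$
\int_{-T}^T\langle t\rangle^{-8}|\rho(t)-P(it)|^2dt\lesssim\delta^2T^{2b+1}=h^{2s}.
$$
Since $T/R\to0$, we have $\lambda(it)=1+o(1)$ on $[-T,T]$. By (5), $|\Phi_{V\omega}(it)|\lesssim|\tilde\Phi_\omega(it)|+\langle t\rangle^b|e(t)|$ there. Admissibility and Lemma 2.1(c), applied under $\tilde\theta$, then give
$$
\int_{-T}^T\langle t\rangle^8|\Phi_{V\omega}(it)|^2dt\lesssim1+T^8h^{2s}\lesssim1 .
$$
By the Cauchy–Schwarz inequality, replacing $\rho(t)$ by $P(it)$ in the definition of $N_\omega$ costs $O(h^s)$. That is,
$$
N_\omega(y)=K_h^P*\mu_{V\omega}(y)+O(h^s).
$$
Apply (D.2) to $V\omega$. By Proposition 3.1,
$$
V\omega=\omega+\sum_{j=2}^{6s}u_j\omega^{(j)}+O(h^s+\nu^2)\quad\text{in }\mathcal P_D .
$$
The products $c_ju_l$ are $O(\nu^2)$, and $h^{s-1}\nu\le h^s+\nu^2$. This gives (10). $\square$

## Appendix E: Proofs of Theorems 5.1 and 5.2

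**The perturbation.** Fix an integer $p\ge b$, a small $\alpha>0$, and a smooth function $\psi$ supported in $(-1/2,1/2)$ with $\psi(0)=1$. Let $t_j$ be the sum of the binary digits of $j$. Put $y_0=m_0(x_0)$ and
$$
v(z)=\alpha h^s\sum_{j=0}^{2^p-1}(-1)^{t_j}\,\psi\{(z-y_0)/h-j\}.
$$
These are Prouhet's signs. The sum $\sum_j(-1)^{t_j}F(j)$ is a $p$-fold finite difference of $F$, so it is $O(\sup|F^{(p)}|)$. Suppose that $Q(z,v)$ is odd in $v$ and smooth in $z$. Substituting $z=y_0+h(u+j)$ on each bump gives
$$
\Big|\int Q\{z,v(z)\}\,dz\Big|\lesssim h^{p+1}\int_{-1/2}^{1/2}\sup_z\big|\partial_z^pQ\{z,\alpha h^s\psi(u)\}\big|\,du, \tag{E.1}
$$
where the supremum is over a small neighborhood of $y_0$.

Assume $m_0'(x_0)\ne0$. Let $r$ be the local inverse of $m_0$ at $x_0$, and let $q=f_0(r)|r'|$. Near $x_0$, define $m_\pm$ as the inverse of $r\pm v$, and put $f_\pm=q(m_\pm)|m_\pm'|$. Leave $m_0$ and $f_0$ unchanged elsewhere.

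The $f_\pm$ are densities, by a change of variables. The formulas for derivatives of an inverse function give
$$
\|m_\pm-m_0\|_{C^s}+\|f_\pm-f_0\|_{C^{s-1}}\lesssim\alpha .
$$
Since $m_\pm(x_0\pm\alpha h^s)=y_0$, we also have $|m_+(x_0)-m_-(x_0)|\gtrsim\alpha h^s$.

The corresponding densities $\pi_\pm$ of $(W,Y)$ satisfy
$$
\pi_+(w,y)-\pi_-(w,y)=\int Q_w\{z,v(z)\}\,g(y-z)\,dz,
$$
$$
Q_w(z,v)=q(z)\big[f_U\{w-r(z)-v\}-f_U\{w-r(z)+v\}\big],
$$
where $f_U$ is the normal density of $U$. The function $Q_w$ is odd in $v$. Its $z$-derivatives of order at most $p$ are $O\{|v|\,\mathcal E(w)\}$, where $\mathcal E(w)=\exp\{-w^2/(2\sigma^2)+C|w|\}$.

**Proof of Theorem 5.1.** The perturbation is confined to a shrinking neighborhood of $x_0$, away from $\Xi$. For small $\alpha$ and large $n$, both parameters therefore lie in $\Theta$. They have the same $\Xi$ and $m(\Xi)$ as $\theta_0$, and $x_0\in I_\eta$ for both. Condition G gives
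$$
\pi_-(w,y)\gtrsim\exp\{-w^2/(2\sigma^2)-C|w|-2a|y|\}.
$$
Let $\hat Q_w(t)=\int Q_w\{z,v(z)\}e^{(\pm a+it)z}dz$, for either sign. By (E.1) and Plancherel's identity,
$$
|\hat Q_w(t)|\lesssim\alpha h^{s+1}(h\langle t\rangle)^p\,\mathcal E(w),\qquad\int|\hat Q_w|^2\lesssim\alpha^2h^{2s+1}\mathcal E(w)^2 .
$$
Use the first bound for $|t|\le T$ and the second for $|t|>T$. As $p\ge b$, Condition G and Plancherel's identity give
$$
\int e^{\pm2ay}(\pi_+-\pi_-)^2dy\lesssim\int\langle t\rangle^{-2b}|\hat Q_w(t)|^2dt\lesssim\alpha^2h^{2s+2b+1}\mathcal E(w)^2 .
$$
Integrating in $w$ yields $\chi^2(\pi_+,\pi_-)\lesssim\alpha^2/n$. For small $\alpha$, the two laws of the sample are within $1/2$ in total variation. Le Cam's two-point inequality (Tsybakov 2009, Chapter 2) completes the proof. $\square$

**Proof of Theorem 5.2.** Here we take $h=n^{-2/p}$, with $p>2s/\gamma'$, and choose $\alpha$ small enough for the alternatives to lie in $\mathcal V$.

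In case (i), use the same pair and apply (E.1) to $Q_w(z,v)g(y-z)$. The derivatives of the normal density $g$ have integrable envelopes over bounded shifts. Hence $\|\pi_+-\pi_-\|_1\lesssim h^p$.

In case (ii), center $v$ at $x_0$ instead of $y_0$, and take $m_\pm=m_0\pm v$ and $f_\pm=f_0$. Apply (E.1), in the variable $x$, to
$$
f_0(x)f_U(w-x)\{g(y-y_0-v)-g(y-y_0+v)\}.
$$
The last factor is odd in $v$, free of $x$, and has $L^1(dy)$ norm at most two. Again $\|\pi_+-\pi_-\|_1\lesssim h^p$.

In both cases the laws of the sample are within $O(nh^p)=o(1)$ in total variation. The regression values at $x_0$ differ by at least a multiple of $n^{-2s/p}$, which exceeds $2n^{-\gamma'}$ for large $n$. The two-point inequality gives the result. $\square$
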